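# Schauder estimates for nonuniformly parabolic equations and the sharp gap $q\le p+\alpha$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_t=\operatorname{div}A(x,t,Du)$, where $A$ has general $(p,q)$-growth, is $\alpha$-Hölder continuous in $x$, and is only measurable in $t$. For every $p>1$ we prove that the gradient is locally bounded and Hölder continuous, for bounded solutions if $q<p+\alpha$ and for continuous solutions if $q=p+\alpha$. For every $q>p+\alpha$ we construct a Hölder continuous solution of the double phase equation whose gradient blows up. The positive result is new already for the parabolic double phase equation, and it improves the known theory of bounded minimizers in the elliptic case.

## 1. Introduction

We ask whether Hölder continuity of the coefficients implies Hölder continuity of $Du$ for scalar equations
$$u_t=\operatorname{div}A(x,t,Du)\tag{1.1}$$
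with $(p,q)$-growth. The most studied example is the double phase equation
$$u_t=\operatorname{div}\big(|Du|^{p-2}Du+a(x,t)|Du|^{q-2}Du\big),\qquad a\ge0.\tag{1.2}$$

### Previous results

*Elliptic problems.* De Filippis and Mingione established Schauder theory for general $(p,q)$-growth in [10], and reached the range $q/p<1+\alpha/n$ in [11]. For bounded minimizers with $p\le n$ and $q<p+\alpha\min\{1,p/2\}$, they proved $Du\in L^s_{\rm loc}$ for every finite $s$ [11]. For the double phase functional, Colombo and Mingione [7] proved gradient Hölder continuity of bounded minimizers when $q\le p+\alpha$; see also [2].

*General parabolic equations.* Schauder estimates are known for $p$-growth [3, 20] and for Orlicz growth [1]. Under $(p,q)$-growth, the known gradient bounds require differentiability in $x$. It is classical in Bögelein–Duzaar–Marcellini [4] and Singer [25], and of Sobolev type in De Filippis [9].

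*Equation (1.2).* For $p\ge2$ and $a\in C^{\alpha,\alpha/2}$, the following are known:

- higher integrability and Calderón–Zygmund estimates if $q\le p+2\alpha/(n+2)$ [17, 18];
- higher integrability for bounded solutions if $q\le p+\alpha$ [6, 15], and in a larger range for Hölder continuous solutions [22];
- Hölder continuity of bounded solutions if $q\le p+\alpha$ [19].

Sen and Siltakoski [24] proved Lipschitz bounds for $q\le p+1$ when $a$ is Lipschitz in $x$, and continuous and almost nondecreasing in $t$. Oh [23] proved gradient regularity when $a$ depends only on $t$. He also notes that none of the parabolic gap bounds was known to be sharp.

To our knowledge, neither boundedness nor continuity of $Du$ was known for (1.2) with a general Hölder coefficient $a\geq 0$.

### Results

Let $n\ge2$, $1<p\le q$, $\alpha\in(0,1]$, $\mu\in[0,1]$ and $\nu,L,K>0$. Write $Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^2,t_0)$ and $Q_r=Q_r(0,0)$, and let $R\le1$. We always assume that the Carathéodory field $A$ satisfies
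$$|A(x,t,z)|\le L(1+|z|)^{q-1},\tag{A1}$$
$$\mathcal M(z,z'):=(A(x,t,z)-A(x,t,z'))\cdot(z-z')\ge\nu(\mu+|z|+|z'|)^{p-2}|z-z'|^2,\tag{A2}$$
$$|A(x,t,z)-A(y,t,z)|\le K|x-y|^\alpha(1+|z|)^{q-1}.\tag{A3}$$

The next three conditions are assumed only where stated.

- **(A4)** $A(x,t,\cdot)\in C^1(\mathbb R^n\setminus\{0\})$ and $|\partial_zA|\le L(\mu+|z|)^{p-2}(1+|z|)^{q-p}$.
- **(S)** Condition (A4) holds and $\partial_zA$ is symmetric.
- **(DP)** There is a bounded measurable $a\ge0$ with $|a(x,t)-a(y,t)|\le K|x-y|^\alpha$ such that, with $H(z)=|z|^p+a(x,t)|z|^q$,
$$A\cdot z\ge\nu H(z)-L,\qquad |A|\le L(1+|z|^{p-1}+a|z|^{q-1}).$$

Equation (1.2) with such an $a$ satisfies all these conditions. Weak solutions are understood in the sense of distributions. We often omit $(x,t)$ from $A$.

**Theorem 1.** *Let $u$ be a bounded weak solution of (1.1) in $Q_R$. Assume either that $Du\in L^q(Q_R)$, or that (DP) holds and $H(Du)\in L^1(Q_R)$. Suppose that one of the following holds:*

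*(a) $q<p+\alpha$;*

*(b) $q=p+\alpha$, $u$ is uniformly continuous, and, if $\alpha=1$, (S) holds.*

*Then $\|Du\|_{L^\infty(Q_{R/2})}\le C$. The constant depends only on $n,p,q,\alpha,\nu,L,K,R,\operatorname{osc}u$ and, in case (b), the modulus of continuity of $u$. If (A4) holds, $Du$ is Hölder continuous on compact subsets of $Q_R$.*

**Theorem 2.** *Let $\gamma\in(0,1)$.*

*(i) Let $q<p+\alpha/(1-\gamma)$. Let $u$ be a bounded weak solution of (1.1) with $Du\in L^q(Q_R)$ that is $\gamma$-Hölder in $x$, uniformly in $t$. Then $Du\in L^\infty(Q_{R/2})$. If (A4) holds, $Du$ is Hölder continuous on compact subsets of $Q_R$.*

*(ii) Let $q=p+\alpha/(1-\gamma)$ and $\theta=(1-\gamma)p+2\gamma$. There are a coefficient $0\le a\in C^{\alpha,\alpha/\theta}(\overline{Q_1})$ and a solution $u\in C^\infty(Q_1)\cap C^{\gamma,\gamma/\theta}(\overline{Q_1})$ of (1.2) such that $Du\in L^q(Q_1)$ and $|Du(0,t)|\to\infty$ as $t\uparrow0$.*

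Here $C^{\alpha,\beta}$ means $\alpha$-Hölder in $x$ and $\beta$-Hölder in $t$.

Every $q>p+\alpha$ has the form in (ii). Thus, over coefficients that are $\alpha$-Hölder in $x$, **the gradient bound for continuous solutions of (1.2) holds if and only if $q\le p+\alpha$**, for all $n$ and $p$. In the elliptic case, by contrast, the admissible gap exceeds $\alpha$ when $p>n$. For $p\le2$ the coefficient in (ii) belongs to $C^{\alpha,\alpha/2}$.

**Corollary 3 (double phase).** *Let $2\le p<q\le p+\alpha$ and $0\le a\in C^{\alpha,\alpha/2}$. Every locally bounded weak solution $u\in C(0,T;L^2(\Omega))\cap L^q(0,T;W^{1,q}(\Omega))$ of (1.2) has locally Hölder continuous gradient. Boundedness need not be assumed if also $q<p(n+2)/n$, and in particular if $q\le p+2\alpha/(n+2)$.*

**Corollary 4 (existence).** *Let $q<p+\alpha$, let $\Omega$ be bounded and open, and let $\varphi$ be Lipschitz on $\overline\Omega\times[0,T]$. Then (1.1) has a bounded weak solution in $\Omega\times(0,T)$ with $u-\varphi\in L^p(0,T;W^{1,p}_0(\Omega))$, with $\|(u-\varphi)(t)\|_{L^2}\to0$ as $t\downarrow 0$, and with $Du\in L^\infty_{\rm loc}$. Under (A4), $Du$ is locally Hölder continuous.*

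For the elliptic statement, let $f(x,z)$ be a Carathéodory integrand, $C^1$ in $z$, with $\nu|z|^p\le f\le L(1+|z|)^q$ and with $A=\partial_zf$ satisfying (A1)–(A3). Put $\mathcal F(w,B)=\int_Bf(x,Dw)$ and
$$\overline{\mathcal F}(w,B)=\inf\Big\{\liminf_j\mathcal F(w_j,B):\ w_j\in W^{1,q}(B),\ w_j\rightharpoonup w\text{ in }W^{1,p}(B)\Big\}.$$
As in [11], $u$ is a local minimizer of $\overline{\mathcal F}$ if, for every ball $B\Subset\Omega$, the value $\overline{\mathcal F}(u,B)$ is finite and minimal in $u+W_0^{1,p}(B)$. This includes the minimizers of $\mathcal F$ without Lavrentiev gap.

**Corollary 5 (elliptic case).** *Locally bounded local minimizers of $\overline{\mathcal F}$ are locally Lipschitz if (a) holds, or if (b) holds locally. Under (A4), their gradient is locally Hölder continuous.*

We do not decide whether continuity can be replaced by boundedness in (b) for a general field $A$.

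### Method

We start from the finite difference scheme of De Filippis [8] for $(p,q)$ obstacle problems, which builds on Esposito–Leonetti–Mingione [13]. One compares the solution with its translate using only monotonicity, pays $|h|^\alpha\int|Du|^q$ for the coefficients, and reabsorbs the excess power in a regularized problem. With Hölder coefficients, this yields a limited gain of integrability in [8].

We localize that comparison to the superlevel sets of the difference quotient $w_h$, and combine it with the identity
$$w_{2h}(x)=\tfrac12\big(w_h(x)+w_h(x+he)\big).$$
If $w_{2h}\le k$, the set $\{w_h>k\}$ cannot contain both $x$ and $x+he$. Hence $(w_h-k)_+$ satisfies a Poincaré inequality at scale $h$. It follows that halving $h$ raises $\sup w_h$ by at most a positive power of $h$, and these increments are summable.

The gradient bound uses no frozen equation and no intrinsic geometry. The comparison of dyadic steps is in the spirit of Marchaud's inequality and of the Ishii–Lions method [14]. Passing through all $L^s$ spaces on the way to $L^\infty$ follows the plan of [11].

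## 2. The halving inequality

In Sections 2 and 3, $u$ is a weak solution in $Q_R$ with $Du\in L^q(Q_R)$ and $\operatorname{osc}u\le\omega$, where $\omega>0$. No gap condition is assumed unless stated.

Constants $c$ depend only on $n,p,q,\alpha,\nu,L$. Constants $C$ may also depend on $K,\omega,R$. Put $m=\max\{2,p\}$ and
$$q_0=\begin{cases}q-1&\text{if }\alpha=1,\ q=p+1\text{ and (S) holds},\\ q&\text{otherwise.}\end{cases}$$

If $G\ge1+|z|+|z'|$, then (A2) gives
$$\mathcal M(z,z')\ge\nu G^{p-m}|z-z'|^m.\tag{2.1}$$
Since $y\le\sigma+\sigma^{1-m}y^m$ for $y\ge0$ and $\sigma>0$, taking $y=|z-z'|/G$ yields
$$|z-z'|\le\sigma G+\sigma^{1-m}G^{1-m}|z-z'|^m\le\sigma G+\nu^{-1}\sigma^{1-m}G^{1-p}\mathcal M(z,z').\tag{2.2}$$

Fix a unit vector $e$. Suppressing $t$, set $g=1+|Du|$ and
$$w_h(x)=\frac{u(x+he)-u(x)}h,\qquad G_h(x)=g(x)+g(x+he)+\int_0^1g(x+\tau he)\,d\tau.$$
Then $|w_h|\le G_h$, and $G_h/3$ is an average of translates of $g$.

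**Lemma 2.1.** *Let $0<h\le d$, $r+3d\le R$, $k\ge1$ and $\sigma>0$. With $E=Q_{r+2d}\cap\{w_h>k\}$,*
$$\iint_{Q_r}(w_h-k)_+\le\iint_{Q_r}(w_{2h}-k)_++\iint_E\Big[\sigma G_h+\sigma^{1-m}k^{1-p}\big(cKh^\alpha G_h^q+Cd^{-2}hG_h^{q_0}\big)\Big].$$

*Proof.* Write $z=Du(x,t)$, $z'=Du(x+he,t)$, $G=G_h$ and $\mathcal M=\mathcal M(z,z')$. Let $\psi=h(w_h-k)_+$. Then
$$0\le\psi\le\min\{\omega,hG\},\qquad D\psi=(z'-z)\mathbf 1_{\{w_h>k\}}.$$

*Step 1: energy on the level set.* The function $hw_h$ solves $\partial_t(hw_h)=\operatorname{div}(F_1+F_2)$, where
$$F_1=A(x,t,z')-A(x,t,z),\qquad F_2=A(x+he,t,z')-A(x,t,z').$$
Both fields lie in $L^{q'}$, and $|F_2|\le Kh^\alpha G^{q-1}$.

Choose a smooth $0\le\eta\le1$ that equals $1$ on $Q_{r+d}$, vanishes near the parabolic boundary of $Q_{r+2d}$, and satisfies $|D\eta|^2+|\eta_t|\le cd^{-2}$. Test with $\eta^2\psi$. This is justified by mollification, because $w_h$ is bounded and $Dw_h\in L^q$. Dropping the nonnegative final-time term gives
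$$\iint_E\eta^2\mathcal M\le\iint_E\Big[Kh^\alpha G^q+2\eta|D\eta|\,|F_1+F_2|\psi+|\eta_t|\psi^2\Big].$$
The last term in the bracket is at most $cd^{-2}\omega hG$. By (A1), the middle term is at most $cd^{-1}hG^q$, which suffices when $q_0=q$.

Suppose $q_0=q-1$, so that $q>2$ and $\alpha=1$. Then $F_1=P(z'-z)$, where $P=\int_0^1\partial_zA(z+\tau(z'-z))\,d\tau$ is symmetric and nonnegative. Hence $|F_1|^2\le|P|\mathcal M$. If $|z|+|z'|\ge1$, then (A4) gives $|P|\le cG^{q-2}$. Otherwise $|F_1|\le c$. Therefore
$$2\eta|D\eta|\,|F_1+F_2|\psi\le\tfrac12\eta^2\mathcal M+cd^{-2}G^{q-2}\psi^2+cd^{-1}(1+KhG^{q-1})\psi\le\tfrac12\eta^2\mathcal M+Cd^{-2}hG^{q-1}.$$
In both cases,
$$\iint_{Q_{r+d}\cap\{w_h>k\}}\mathcal M\le\iint_E\big(2Kh^\alpha G^q+Cd^{-2}hG^{q_0}\big).\tag{2.3}$$

*Step 2: comparison of the two step sizes.* Since $\min\{w_h(x),w_h(x+he)\}\le w_{2h}(x)$,
$$(w_h(x)-k)_+\le(w_{2h}(x)-k)_++h^{-1}|\psi(x+he)-\psi(x)|.$$
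The integral of the last term over $Q_r$ is at most
$$\iint_{Q_{r+d}}|D\psi|=\iint_{Q_{r+d}\cap\{w_h>k\}}|z'-z|.$$
On this set $G>k$, so $G^{1-p}\le k^{1-p}$. Now apply (2.2) and (2.3). ∎

**Lemma 2.2.** *Let $0<\ell\le d$, $r+3d\le R$, $k\ge1$ and $\sigma>0$. Suppose that $w_\ell\le k$ in $Q_r$ for every direction $e$. Then*
$$\iint_{Q_r}(g-3nk)_+\le\iint_{Q_{r+3d}\cap\{g>k/6\}}\Big[c\sigma g+\sigma^{1-m}k^{1-p}\big(cK\ell^\alpha g^q+Cd^{-2}\ell g^{q_0}\big)\Big].\tag{2.4}$$

*Proof.* On $\{w_h>k\}$ we have $G_h\le6(G_h/3-k/6)_+$. By Jensen's inequality, for $\tau\ge1$ and $h\le d$,
$$\iint_{Q_{r+2d}\cap\{w_h>k\}}G_h^\tau\le6^\tau\iint_{Q_{r+3d}}(g-k/6)_+^\tau\le6^\tau\iint_{Q_{r+3d}\cap\{g>k/6\}}g^\tau.$$

Apply Lemma 2.1 with $h_j=2^{-j}\ell$ and $\sigma_j=2^{-j\alpha/m}\sigma$, for $j\ge1$. We have
$$\sigma_j^{1-m}h_j^\alpha=2^{-j\alpha/m}\sigma^{1-m}\ell^\alpha,\qquad \sigma_j^{1-m}h_j\le2^{-j\alpha/m}\sigma^{1-m}\ell.$$
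Sum over $j$. The inequalities telescope, $(w_\ell-k)_+=0$, and $w_{h_j}\to D_eu$ in $L^1(Q_r)$. Thus $\iint_{Q_r}(D_eu-k)_+$ is bounded by the right side of (2.4). Finally, $(g-3nk)_+\le\sum_{i,\pm}(\pm D_iu-k)_+$. ∎

## 3. A priori estimates

Put $\beta=\alpha/(6m)$, let $N$ be the least integer with $N\beta>4(n+2)$, and set $s_0=Nq$. Note that $N>2(n+2)$ and $s_0>p+1$.

**Proposition 3.1.** *If $\iint_{Q_{7R/8}}g^{s_0}\le S<\infty$, then $\|Du\|_{L^\infty(Q_{R/2})}\le C(S)$.*

*Proof.* In this proof $C$ may depend on $S$.

*Step 1: a Hölder estimate.* Solutions of $u_t=\operatorname{div}F$ satisfy the parabolic Poincaré inequality
$$\iint_{Q_\rho(X)}|u-(u)_{Q_\rho(X)}|\le c\rho\iint_{Q_\rho(X)}(|Du|+|F|).$$
Here $|Du|+|A(Du)|\le cg^q$ is bounded in $L^{2(n+2)}(Q_{7R/8})$. So the mean oscillation of $u$ on any $Q_\rho(X)\subset Q_{7R/8}$ is at most $C\rho^{1/2}$. Campanato's characterization gives
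$$|u(x,t)-u(y,t')|\le C\big(|x-y|+|t-t'|^{1/2}\big)^{1/2}\quad\text{in }Q_{3R/4}.\tag{3.1}$$

*Step 2: one halving.* We claim that there is $h_*\in(0,R/8]$, depending only on the same quantities as $C$, with the following property. Let $h\le h_*$, $d=h^{\alpha/4}$, $k\ge1$ and $r+(2N+2)d\le3R/4$. Then
$$w_{2h}\le k\ \text{ in }Q_{r+(2N+2)d}\quad\Longrightarrow\quad w_h\le k+(N+1)h^\beta\ \text{ in }Q_r.\tag{3.2}$$

Put $\vartheta=h^\beta$ and, for $0\le i\le N$,
$$r_i=r+d+2(N-i)d,\qquad E_i=Q_{r_i}\cap\{w_h>k+i\vartheta\}.$$
Use Lemma 2.1 with radius $r_{i+1}$, level $k+i\vartheta$ and $\sigma=\vartheta^3$. The term containing $w_{2h}$ vanishes. Also $h^\alpha+d^{-2}h\le2h^{\alpha/2}=2\sigma^m$. Hence
$$\vartheta|E_{i+1}|\le C\vartheta^3\iint_{E_i}G_h^q.$$
Now $G_h^q\le\vartheta^{-1}+\vartheta^{N-1}G_h^{Nq}$ and $\iint_{Q_{r_0}}G_h^{Nq}\le3^{Nq}S$. Therefore
$$|E_{i+1}|\le C\vartheta|E_i|+C\vartheta^{N+1},$$
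and after $N$ steps $|E_N|\le Ch^{N\beta}$.

Suppose $w_h(X)>k+(N+1)\vartheta$ at some $X\in Q_r$. The cylinder $Q_{h^4}(X)$ lies in $Q_{r+d}$. By (3.1), $w_h$ oscillates on it by at most $Ch$, which is less than $\vartheta$ for small $h$. So $Q_{h^4}(X)\subset E_N$, which gives $h^{4(n+2)}\le Ch^{N\beta}$. This is false for small $h$, and (3.2) follows.

*Step 3: summation.* Choose $h_0\le h_*$ so small that, with $h_j=2^{-j}h_0$,
$$(2N+2)\sum_{j\ge1}h_j^{\alpha/4}\le R/4.$$
Start from $w_{h_0}\le1+\omega/h_0$ in $Q_{3R/4}$ and apply (3.2) repeatedly. For every $j$,
$$w_{h_j}\le1+\frac\omega{h_0}+(N+1)\sum_{i\ge1}h_i^\beta\quad\text{in }Q_{R/2}.$$
Let $j\to\infty$. Since $e$ is arbitrary, the proposition follows. ∎

**Lemma 3.2.** *Let $\gamma\in[0,1)$ and $q<p+\alpha/(1-\gamma)$. Suppose $|u(x,t)-u(y,t)|\le\omega_\gamma|x-y|^\gamma$ in $Q_R$. Then $g\in L^s(Q_r)$ for all $s<\infty$ and $r<R$.*

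For $\gamma=0$, the hypothesis on $u$ holds with $\omega_0=\omega$.

*Proof.* Define $\kappa>0$ by $m\kappa=p+\alpha/(1-\gamma)-q$. Suppose that for some $s\ge q$ we have $g\in L^s(Q_r)$ for all $r<R$. This holds for $s=q$.

Fix $r,d$ with $r+3d<R$. For large $k$, Lemma 2.2 applies with $\ell=(\omega_\gamma/k)^{1/(1-\gamma)}$ and $\sigma=k^{-\kappa}$. For $\tau\le s$ we have $\iint_{Q_{r+3d}\cap\{g>k/6\}}g^\tau\le C'k^{\tau-s}$, with $C'$ independent of $k$. Hence
$$k\,|Q_r\cap\{g>4nk\}|\le C'k^{1-s}\big(\sigma+\sigma^{1-m}k^{-m\kappa}\big)=2C'k^{1-s-\kappa}.$$
Thus $g\in L^{s+\kappa/2}(Q_r)$ for all $r<R$, and we iterate. ∎

**Proposition 3.3.** *There is $\varepsilon_0=\varepsilon_0(n,p,q,\alpha,\nu,L)>0$ such that $\|Du\|_{L^\infty(Q_{R/2})}\le C$ in each of the following cases:*

*(i) $q<p+\alpha$;*

*(ii) $q=p+\alpha$, $K\omega^\alpha\le\varepsilon_0$, $Du\in L^{s_0}(Q_r)$ for all $r<R$, and (S) holds if $\alpha=1$.*

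*Proof.* Let $s=s_0$ and $I(r)=\iint_{Q_r}g^s$. For $r<R$ this is finite, by Lemma 3.2 in case (i) and by assumption in case (ii). In both cases $q_0<p+1$.

Let $r+3d\le15R/16$ and $k_0=1+\omega/d$. For $k\ge k_0$, apply (2.4) with $\ell=\omega/k$. Multiply by $k^{s-2}$ and integrate over $k\geq k_0$. On the left, use
$$\int_{k_0}^\infty k^{s-2}(g-3nk)_+\,dk\ge c^{-1}g^s-k_0^{s-1}g.$$
On the right, extend the integration to $0<k<6g$. These integrals converge because $s>p+1$. We obtain
$$I(r)\le\iint_{Q_{r+3d}}\Big[c\sigma g^s+\sigma^{1-m}\big(cK\omega^\alpha g^{s-(p+\alpha-q)}+Cd^{-2}g^{s-(p+1-q_0)}\big)+ck_0^{s-1}g\Big].$$

Fix $\sigma$ by $c\sigma=1/8$, and then $\varepsilon_0$ by $c\sigma^{1-m}\varepsilon_0=1/8$. In case (ii), the term containing $K\omega^\alpha$ is at most $g^s/8$. All remaining powers of $g$ are strictly smaller than $s$. Young's inequality therefore gives
$$I(r)\le\tfrac12I(r+3d)+Cd^{-b}$$
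for some $b=b(n,p,q,\alpha)$. The standard iteration lemma on $[7R/8,15R/16]$ yields $I(7R/8)\le C$. Now apply Proposition 3.1. ∎

## 4. Proof of Theorem 1 and Theorem 2(i)

### 4.1. Regularized problems

Let $\Psi(z)=\frac1q(\mu^2+|z|^2)^{q/2}$ and $A_\delta=A+\delta\,\partial_z\Psi$, for $0<\delta\le1$.

The field $A_\delta$ satisfies (A1)–(A3) with the same $\nu,K$ and with $L+c$ in place of $L$. It satisfies (S) if $A$ does. From now on, $\varepsilon_0$ refers to these constants.

The field $A_\delta$ also satisfies (A1)–(A3) with the exponents $(q,q)$ and a $\delta$-dependent $\nu$. So Lemma 3.2, with $\gamma=0$, applies to its bounded solutions with gradient in $L^q$. For such solutions, the qualitative integrability hypothesis of Proposition 3.3(ii) holds automatically.

**Lemma 4.1.** *Let $Q=\Omega\times(t_0,t_1)$ be bounded. Let $\varphi\in L^\infty(Q)$ satisfy $D\varphi\in L^q(Q)$ and $\varphi_t=\operatorname{div}J$ with $J\in L^{q'}(Q)$. Then $v_t=\operatorname{div}A_\delta(Dv)$ has a weak solution $v=\varphi+\psi$ with*
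$$\psi\in L^q(t_0,t_1;W_0^{1,q}(\Omega))\cap C([t_0,t_1];L^2(\Omega)),\qquad\psi(t_0)=0.$$
*For every $\tau\in[t_0,t_1]$,*
$$\frac12\int_\Omega\psi(\tau)^2+\int_{t_0}^\tau\!\!\int_\Omega(A(Dv)-J)\cdot D\psi\le\delta\iint_Q(1+|D\varphi|)^q.\tag{4.1}$$
*Moreover,*
$$\inf\varphi-c|Q|^{1/(n+2)}\le v\le\sup\varphi+c|Q|^{1/(n+2)}.\tag{4.2}$$

*Proof.* The equation $\psi_t=\operatorname{div}(A_\delta(D\varphi+D\psi)-J)$ is monotone and coercive, with standard $q$-growth. Existence and the energy identity follow from [21, Chapter 2, §1], in the space $W_0^{1,q}\cap L^2$. Convexity gives $\partial_z\Psi(Dv)\cdot D\psi\ge-\Psi(D\varphi)$, and (4.1) follows.

For $k\ge\sup\varphi$ we have $0\le(v-k)_+\le\psi_+$. So $(v-k)_+$ has zero initial and lateral values, and it can be used as a test function through Steklov averages. By (A1) and (A2), $A_\delta(z)\cdot z\ge c^{-1}|z|^p-c$. Hence
$$\sup_t\int_\Omega(v-k)_+^2+\iint_Q|D(v-k)_+|^p\le c|\{v>k\}|.$$
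For functions $\phi$ with zero lateral values, the embedding [12, Chapter I, Proposition 3.1] states
$$\iint|\phi|^{p(n+2)/n}\le c\Big(\sup_t\int\phi^2\Big)^{p/n}\iint|D\phi|^p.$$
Thus, for $l>k$,
$$(l-k)^{p(n+2)/n}|\{v>l\}|\le c|\{v>k\}|^{1+p/n}.$$
Stampacchia's lemma gives the upper bound in (4.2). The lower bound is symmetric. ∎

### 4.2. The gradient bound in Theorem 1

Let $X\in\overline{Q_{R/2}}$, $\rho\le R/4$ and $Q=Q_\rho(X)$. We apply Lemma 4.1 in $Q$, with data $\varphi$ lying between the infimum and supremum of $u$ on $Q_{2\rho}(X)$. Then
$$\operatorname{osc}_Qv\le\operatorname{osc}_{Q_{2\rho}(X)}u+c\rho.$$
In case (a), take $\rho=R/4$. In case (b), choose $\rho$, independently of $X$, so that the right side is at most $(\varepsilon_0/K)^{1/\alpha}$. Proposition 3.3 gives
$$\|Dv\|_{L^\infty(Q_{\rho/2}(X))}\le C,\tag{4.3}$$
with $C$ as in Theorem 1 and independent of $\delta$ and $\varphi$.

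It remains to find such solutions with $Dv\to Du$ in distributions. Then (4.3) passes to $u$, and the cylinders $Q_{\rho/2}(X)$ cover $Q_{R/2}$.

**Case 1: $Du\in L^q$.** Take $\varphi=u$ and $J=A(Du)$. By (4.1) and (A2), $v\to u$ in $L^2(Q)$ as $\delta\to0$.

**Case 2: (DP) holds and $H(Du)\in L^1$.** Constants in this case may depend on $u$ and $a$, since they do not enter (4.3). A superscript $\varepsilon$ denotes convolution in $x$ with a standard even mollifier, where $\varepsilon<\rho/2$.

We use a well-known inequality (cf. [2, 7]). If $|\phi|\le M$, then $|D\phi^\varepsilon|\le cM/\varepsilon$. Since $q-p\le\alpha$,
$$a(x,t)|D\phi^\varepsilon|^q\le\Big(\inf_{B_\varepsilon(x)}a(\cdot,t)\Big)|D\phi^\varepsilon|^q+K(cM)^{q-p}|D\phi^\varepsilon|^p.$$
Jensen's inequality then gives
$$H(D\phi^\varepsilon)\le C(M)\,[H(D\phi)]^\varepsilon.\tag{4.4}$$

Let $F=A(Du)$, which lies in $L^{q'}$ by (DP). Take $\varphi=u^\varepsilon$, $J=F^\varepsilon$ and $\delta=\varepsilon^{q+1}$. The right side of (4.1) tends to zero as $\varepsilon\to0$.

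Extend $\psi=v-u^\varepsilon$ by zero to $Q'$, the cylinder with the same time interval as $Q$ and twice the radius. By (4.2), $\psi$ is bounded uniformly in $\varepsilon$. Moving the mollifier onto the test function (cf. [5]), we obtain from (4.1)
$$\iint_QA(Dv)\cdot D\psi\le\iint_{Q'}F\cdot D\psi^\varepsilon+o(1).\tag{4.5}$$

By (4.4),
$$\iint_QH(Du^\varepsilon)\le C,\qquad \iint_{Q'}H(D\psi^\varepsilon)\le C\iint_QH(Dv)+C.$$
Using (DP) and Young's inequality in (4.5), we get $\nu\iint_QH(Dv)\le\frac\nu2\iint_QH(Dv)+C$. Hence $H(Dv)$, $H(D\psi)$ and $H(D\psi^\varepsilon)$ are bounded in $L^1$.

Split $A=A_1+a^{1/q}A_2$, where
$$A_1=\frac{(1+|z|^{p-1})A}{1+|z|^{p-1}+a|z|^{q-1}},\qquad A_2=\frac{a^{1/q'}|z|^{q-1}A}{1+|z|^{p-1}+a|z|^{q-1}}.$$
Then $|A_1|^{p'}+|A_2|^{q'}\le c(1+H)$. We draw two conclusions.

First, (4.4) and Vitali's theorem give $A_1(Du^\varepsilon)\to A_1(Du)$ in $L^{p'}(Q)$ and $A_2(Du^\varepsilon)\to A_2(Du)$ in $L^{q'}(Q)$. Thus
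$$\iint_Q(F-A(Du^\varepsilon))\cdot D\psi\to0.$$

Second, $\xi_\varepsilon=D\psi^\varepsilon-D\psi$ tends weakly to zero in $L^p$, because $\iint\xi_\varepsilon\cdot\zeta=\iint D\psi\cdot(\zeta^\varepsilon-\zeta)$ for $\zeta\in L^{p'}$. The sequence $a^{1/q}\xi_\varepsilon$ is bounded in $L^q$, so it tends weakly to zero in $L^q$. Thus
$$\iint_{Q'}F\cdot\xi_\varepsilon\to0.$$

Together with (4.5), these limits give $\iint_Q\mathcal M(Dv,Du^\varepsilon)\to0$. By (2.2), letting first $\varepsilon\to0$ and then $\sigma\to0$, we find $Dv-Du^\varepsilon\to0$ in $L^1(Q)$. Hence $Dv\to Du$ in $L^1(Q)$.

This proves the gradient bound in Theorem 1. The gradient bound in Theorem 2(i) follows directly from Lemma 3.2 and Proposition 3.1.

### 4.3. Hölder continuity of the gradient

We use the Schauder theorem for standard growth. The statement below is the power-growth case of [1, Theorem 1.1]; see [3, 20] for earlier versions.

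> Let $p>1$ and $\alpha'\in(0,1)$. Let $\tilde A$ be a Carathéodory field, $C^1$ in $z\ne0$, that satisfies (A1) and (A3) with $(q,\alpha)$ replaced by $(p,\alpha')$. Suppose that, for some $\lambda_0,\Lambda_0>0$,
> $$\partial_z\tilde A\,\xi\cdot\xi\ge\lambda_0(\mu+|z|)^{p-2}|\xi|^2,\qquad|\partial_z\tilde A|\le\Lambda_0(\mu+|z|)^{p-2}.$$
> Then locally bounded weak solutions of $u_t=\operatorname{div}\tilde A(x,t,Du)$ in the natural energy class have locally Hölder continuous gradient.

Applying the gradient bounds on subcylinders shows that $Du\in L^\infty_{\rm loc}(Q_R)$. In particular, $u$ is continuous by (3.1). Work on a subcylinder where $|Du|\le M$, with $M\ge1$.

Choose a smooth $0\le\chi\le1$ that equals $1$ on $[0,2M]$ and $0$ on $[3M,\infty)$. Choose a smooth nondecreasing $\zeta$ that equals $0$ on $[0,M]$ and $1$ on $[2M,\infty)$. Set
$$\tilde A(x,t,z)=\chi(|z|)A(x,t,z)+\Lambda\zeta(|z|)|z|^{p-2}z.$$
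The derivative of the second term is nonnegative everywhere, and is at least $c^{-1}\Lambda|z|^{p-2}\,\mathrm{Id}$ for $|z|\ge2M$. For large $\Lambda$ it dominates the term in which $\chi$ is differentiated. For $|z|\le2M$, ellipticity follows from (A2). The upper bounds follow from (A1), (A3) and (A4).

So the quoted theorem applies with $\alpha'=\alpha/2$. Since $\tilde A(Du)=A(Du)$, Theorem 1 and Theorem 2(i) are proved. ∎

## 5. Sharpness: proof of Theorem 2(ii)

Put $\lambda=(1-\gamma)(p-1)$, so that $\theta=1+\gamma+\lambda>1$. Write $\langle y\rangle=(1+y^2)^{1/2}$.

**Step 1: the profiles.** We construct smooth functions $U$ (odd) and $\Phi$ (even) on $\mathbb R$ with
$$\Phi'=yU'-\gamma U,\qquad U'\asymp\langle y\rangle^{\gamma-1},\qquad\Phi\asymp\langle y\rangle^{-\lambda}.\tag{5.1}$$

Choose a smooth odd $U_0$ with $U_0'>0$ and $U_0(y)=y^\gamma$ for $y\ge1$. The function $yU_0'-\gamma U_0$ is odd and supported in $[-1,1]$. It therefore has an even primitive $\Phi_0$ supported in $[-1,1]$. Next let
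$$Z(y)=y\langle y\rangle^{-\lambda-2},\qquad\Phi_1(y)=yZ(y)+\frac{1+\gamma}\lambda\langle y\rangle^{-\lambda}.$$
Then $\Phi_1'=yZ'-\gamma Z$ and $\Phi_1\asymp\langle y\rangle^{-\lambda}$. For $\ell\ge1$ define
$$U(y)=U_0(y)+Z(y/\ell),\qquad\Phi(y)=\Phi_0(y)+\ell\,\Phi_1(y/\ell).$$

The identity in (5.1) holds. Moreover,
$$\ell^{-1}|Z'(y/\ell)|\le C\ell^{-1}\langle y/\ell\rangle^{\gamma-1}\le C\ell^{-\gamma}\langle y\rangle^{\gamma-1},$$
and $\ell\Phi_1(y/\ell)\to\infty$ uniformly on $[-1,1]$ as $\ell\to\infty$. So (5.1) holds once $\ell$ is fixed large enough.

**Step 2: the coefficient profile.** Since $(U')^{p-1}\asymp\langle y\rangle^{-\lambda}$, we can fix $\Lambda$ with $\Lambda\Phi\ge(U')^{p-1}$. Define the smooth even function
$$b=\frac{\Lambda\Phi-(U')^{p-1}}{(U')^{q-1}}\ge0.$$
For $y\ge1$, the explicit formulas give
$$U'(y)=y^{\gamma-1}\big(\gamma+y^{-\theta}f_1(1/y)\big),\qquad\Phi(y)=y^{-\lambda}f_2(1/y),$$
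with $f_1,f_2\in C^\infty[0,1]$. Since $(1-\gamma)(q-1)-\lambda=\alpha$ and $\theta>1$, we get $b(y)=y^\alpha f_3(1/y)$ with $f_3\in C^1[0,1]$. Consequently, on $\mathbb R$,
$$b\le C\langle y\rangle^\alpha,\qquad|b'|\le C\langle y\rangle^{\alpha-1},\qquad|\alpha b-yb'|\le C.\tag{5.2}$$

**Step 3: the solution.** For $t<0$ set
$$r=(-\theta\Lambda t)^{1/\theta},\qquad y=x_1/r,\qquad u=r^\gamma U(y),\qquad a=r^\alpha b(y).$$
Since $r'=-\Lambda r^{1-\theta}$, we have
$$u_t=\Lambda r^{\gamma-\theta}(yU'-\gamma U)=\Lambda r^{-1-\lambda}\Phi'(y).$$
The flux in (1.2) equals
$$r^{-\lambda}\big((U')^{p-1}+b\,(U')^{q-1}\big)e_1=\Lambda r^{-\lambda}\Phi(y)e_1.$$
Its divergence is $u_t$, so (1.2) holds classically.

**Step 4: regularity and blow-up.** Regard $a$ and $u$ as functions of $(x_1,r)$. By (5.1) and (5.2),
$$|\partial_{x_1}a|\le C|x_1|^{\alpha-1},\quad|\partial_ra|\le Cr^{\alpha-1},\quad|\partial_{x_1}u|\le C|x_1|^{\gamma-1},\quad|\partial_ru|\le Cr^{\gamma-1}.$$
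For the last bound we used that $\Phi'$ is bounded. Integrating gives $a\in C^{\alpha,\alpha/\theta}(\overline{Q_1})$ and $u\in C^{\gamma,\gamma/\theta}(\overline{Q_1})$.

Finally,
$$|Du|\asymp\big(|x_1|+|t|^{1/\theta}\big)^{\gamma-1}.$$
This blows up at $x=0$ as $t\uparrow0$. It belongs to $L^q(Q_1)$, because $(1-\gamma)q=\theta-2\gamma+\alpha<1+\theta$. ∎

## 6. Proofs of the corollaries

**Corollary 3.** By [19], bounded weak solutions are locally Hölder continuous when $2\le p<q\le p+\alpha$ and $a\in C^{\alpha,\alpha/2}$. So Theorem 1 applies on interior cylinders. By [16], weak solutions in the stated class are locally bounded when $a\in L^\infty$ and $2n/(n+2)<p<q<p(n+2)/n$. ∎

**Corollary 4.** Extend $\varphi_t$ by zero and integrate in $x_1$. This gives $\varphi_t=\operatorname{div}J$ with $J$ bounded. Let $v_\delta=\varphi+\psi_\delta$ be given by Lemma 4.1.

Since $D\varphi$ is bounded, (A1) and (A2) give $(A(Dv_\delta)-J)\cdot D\psi_\delta\ge C^{-1}|D\psi_\delta|^p-C$. By (4.1),
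$$\int_\Omega\psi_\delta(\tau)^2+\int_0^\tau\!\!\int_\Omega|D\psi_\delta|^p\le C(\tau+\delta).\tag{6.1}$$

By (4.2) and Proposition 3.3(i), the $v_\delta$ are uniformly bounded and their gradients are locally uniformly bounded. By (3.1), a subsequence converges locally uniformly to some $u$.

Test the difference of two equations with $\eta(v_\delta-v_{\delta'})$, where $0\le\eta\in C_c^\infty$. This gives
$$\iint\eta\,\mathcal M(Dv_\delta,Dv_{\delta'})\le C_\eta\Big(\sup_{\operatorname{supp}\eta}|v_\delta-v_{\delta'}|+\delta+\delta'\Big).$$
By (2.2), the gradients converge in $L^1_{\rm loc}$. So $u$ solves (1.1) and $Du\in L^\infty_{\rm loc}$. The boundary and initial conditions follow from (6.1). Hölder continuity of $Du$ follows from §4.3. ∎

**Corollary 5.** Fix a ball $B=B_\rho\Subset\Omega$ with $\rho\le1$, and omit $B$ from the functionals. By coercivity and a diagonal argument, there are $u_j\in W^{1,q}(B)$ with $u_j\rightharpoonup u$ in $W^{1,p}$ and $\mathcal F(u_j)\to\overline{\mathcal F}(u)$.

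Truncate $u_j$ at the levels $\inf_Bu-\rho$ and $\sup_Bu+\rho$. This increases the energy by at most $L|\{|u_j-u|>\rho\}|$, which tends to zero. So both convergences persist.

Choose $\delta_j\downarrow 0$ with $\delta_j\int_B\Psi(Du_j)\to0$. Let $v_j$ minimize $\mathcal F(w)+\delta_j\int_B\Psi(Dw)$ in $u_j+W_0^{1,q}(B)$. Then $v_j$ is a stationary solution for $A_{\delta_j}$.

For $k\ge\sup u_j$, testing with $(v_j-k)_+$ gives $\int|D(v_j-k)_+|^p\le c|\{v_j>k\}|$. Sobolev's inequality and Stampacchia's lemma, applied also from below, give $\operatorname{osc}v_j\le\operatorname{osc}_Bu+c\rho$. Taking $\rho$ small in case (b), Proposition 3.3 bounds $Dv_j$ uniformly on $B_{\rho/2}$.

By minimality, $\limsup\mathcal F(v_j)\le\overline{\mathcal F}(u)$. Along a subsequence, $v_j\rightharpoonup v\in u+W_0^{1,p}(B)$. Moreover,
$$\liminf\mathcal F\big(\tfrac{u_j+v_j}2\big)\ge\overline{\mathcal F}\big(\tfrac{u+v}2\big)\ge\overline{\mathcal F}(u).$$
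Integrating (2.1) along a segment gives, with $G=1+|z|+|z'|$,
$$f(x,z)+f(x,z')-2f\big(x,\tfrac{z+z'}2\big)\ge\frac\nu{2m}G^{p-m}|z-z'|^m.$$
For $z=Du_j$ and $z'=Dv_j$, the integral of the left side tends to zero. The first inequality in (2.2) then gives $Du_j-Dv_j\to0$ in $L^1(B)$. Hence $v=u$, and $u$ is locally Lipschitz.

By convexity, $\overline{\mathcal F}=\mathcal F$ on $W^{1,q}$. So $u$ solves the Euler–Lagrange equation, and §4.3 applies. ∎

## References

1. C. A. Antonini, *Schauder estimates for quasilinear parabolic equations with general Orlicz growth*, arXiv:2610.27426.
2. P. Baroni, M. Colombo, G. Mingione, *Regularity for general functionals with double phase*, Calc. Var. PDE 57 (2018).
3. V. Bögelein, F. Duzaar, U. Gianazza, N. Liao, C. Scheven, *Schauder estimates for parabolic $p$-Laplace systems*, arXiv:2507.15722.
4. V. Bögelein, F. Duzaar, P. Marcellini, *Parabolic equations with $p,q$-growth*, J. Math. Pures Appl. 100 (2013).
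5. M. Bulíček, P. Gwiazda, J. Skrzeczkowski, *Parabolic equations in Musielak–Orlicz spaces with discontinuous in time $N$-function*, J. Differential Equations 290 (2021).
6. I. Chlebicka, P. Garain, W. Kim, *Gradient higher integrability of bounded solutions to parabolic double-phase systems*, arXiv:2512.11294.
7. M. Colombo, G. Mingione, *Bounded minimisers of double phase variational integrals*, Arch. Ration. Mech. Anal. 218 (2015).
8. C. De Filippis, *Regularity results for a class of non-autonomous obstacle problems with $(p,q)$-growth*, J. Math. Anal. Appl. 501 (2021).
9. C. De Filippis, *Gradient bounds for solutions to irregular parabolic equations with $(p,q)$-growth*, Calc. Var. PDE 59 (2020).
10. C. De Filippis, G. Mingione, *Nonuniformly elliptic Schauder theory*, Invent. Math. 234 (2023).
11. C. De Filippis, G. Mingione, *The sharp growth rate in nonuniformly elliptic Schauder theory*, Duke Math. J. 174 (2025); arXiv:2401.07160.
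12. E. DiBenedetto, *Degenerate Parabolic Equations*, Springer, 1993.
13. L. Esposito, F. Leonetti, G. Mingione, *Sharp regularity for functionals with $(p,q)$ growth*, J. Differential Equations 204 (2004).
14. H. Ishii, P.-L. Lions, *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*, J. Differential Equations 83 (1990).
15. B. Kim, J. Oh, *Bounded solutions and interpolative gap bounds for degenerate parabolic double phase problems*, arXiv:2511.13454.
16. B. Kim, J. Oh, *Local boundedness for solutions to parabolic double phase problems*, arXiv:2604.14544.
17. W. Kim, *Calderón–Zygmund type estimate for the parabolic double-phase system*, arXiv preprint (2023).
18. W. Kim, J. Kinnunen, K. Moring, *Gradient higher integrability for degenerate parabolic double-phase systems*, Arch. Ration. Mech. Anal. 247 (2023).
19. W. Kim, K. Moring, L. Särkiö, *Hölder regularity for degenerate parabolic double-phase equations*, arXiv:2404.19111.
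20. T. Kuusi, G. Mingione, *New perturbation methods for nonlinear parabolic problems*, J. Math. Pures Appl. 98 (2012).
21. J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.
22. J. Oh, *The Hölder interpolative gap bound for degenerate parabolic double phase problems*, arXiv:2609.29010.
23. J. Oh, *Gradient regularity without gap conditions for parabolic double phase systems with coefficients depending only on time*, arXiv:2611.13529.
24. A. Sen, J. Siltakoski, *Lipschitz regularity for parabolic double phase equations with gradient nonlinearity*, arXiv:2508.16391.
25. T. Singer, *Parabolic equations with $p,q$-growth: the subquadratic case*, Q. J. Math. 66 (2015).
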